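# Tower equivalence, Gaudin algebras and the truncated Fourier transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Michel showed that a class function $\varphi$ on a spetsial reflection group is tower equivalent to its truncated Fourier transform $f(\varphi)$. He asked whether, except for $G_{32}$, the image of $1-f$ is the whole kernel of tower equivalence. We prove this for the infinite series, which are the cases he left open. For these groups and all finite Coxeter groups, we also prove that $\varphi$ and $f(\varphi)$ agree on every Gaudin subalgebra of the group algebra; tower algebras are degenerations of these. For Coxeter groups we identify the Gaudin eigenspaces with Kazhdan–Lusztig cells. This proves the Bonnafé–Rouquier conjecture on one-sided cells for equal parameters.

## 1. Results

Let $W\subset GL(V)$ be a finite complex reflection group of rank $n=\dim V$. Class functions are extended linearly to $\mathbb CW$. Let $R_{W'}$ be the sum of the reflections in a subgroup $W'$, and put $R=R_W$.

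A *tower* is a maximal chain $1=W_0\subset\dots\subset W_n=W$ of parabolic subgroups. Its *tower algebra* is the unital algebra generated by the $R_{W_i}$. Let $\mathcal K_{\rm tow}$ be the space of class functions vanishing on all tower algebras. Two class functions are *tower equivalent* if their difference lies in $\mathcal K_{\rm tow}$.

For each reflection $s$, let $\alpha_s$ be a linear form defining its hyperplane. For $x$ in the complement $V^{\rm reg}$ of these hyperplanes, the elements
$$D_y(x)=\sum_s\frac{\alpha_s(y)}{\alpha_s(x)}\,s\qquad(y\in V)$$
commute [BMR, BR]. They generate the unital *Gaudin algebra* $\mathcal G_x\subset\mathbb CW$. Let $\mathcal K_{\rm Gau}$ be the space of class functions vanishing on all $\mathcal G_x$.

### Previous results

For $W$ irreducible and well generated, with Coxeter element $c$, Chapuy and Douvropoulos [CD] proved
$$\sum_{\chi\in\operatorname{Irr}W}\chi(c^{-1})\chi-\sum_k(-1)^k\Lambda^kV\in\mathcal K_{\rm tow}.\tag{1}$$
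They asked which characters tower algebras separate.

Michel [Mi] explained (1) for spetsial groups by proving $\operatorname{im}(1-f)\subset\mathcal K_{\rm tow}$, where $f$ is Lusztig's Fourier transform truncated to the principal series. For the non-real infinite series, his proof uses axioms of spetses which he notes were not all verified. By computer he found equality for Weyl groups of rank at most 10 and for all primitive spetsial groups except $G_{32}$. He asked whether $G_{32}$ is the only exception.

Bonnafé and Rouquier [BR] conjectured that their Calogero–Moser cells, which can be defined by Gaudin operators, are the Kazhdan–Lusztig cells and afford the same characters. This was known in type $A$ [BGW], in type $B_2$ [BR], and for dihedral groups with equal parameters [BG]. Partial results on the characters for $G(m,1,n)$ are in [La1, JL].

### New results

**Theorem A.** *Let $W$ be irreducible, and either a finite Coxeter group, $G(m,1,n)$ or $G(m,m,n)$. Then*
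$$\operatorname{im}(1-f)=\mathcal K_{\rm tow}=\mathcal K_{\rm Gau}.$$
*If $W$ is a Coxeter group, this space is the orthogonal complement of the Kazhdan–Lusztig cell characters. It is also the space of class functions vanishing on $\mathcal G_x$, for any single real $x\in V^{\rm reg}$.*

Thus Michel's identity extends from tower algebras to all Gaudin algebras, and it accounts for every tower equivalence. Together with his computations for primitive groups, Theorem A answers his question affirmatively. No axiom of spetses is used.

Three points delimit the statement.

* For $E_6,E_7,E_8,F_4,H_3,H_4$, the first equality is Michel's computation, which we quote.
* For $G(m,m,n)$ with $\gcd(m,n)>1$, the literature does not fully determine the Fourier matrix on split characters [LTV, §4B]. We use the completion (2) below, which agrees with Lusztig's matrices in the real cases. The equality $\mathcal K_{\rm tow}=\mathcal K_{\rm Gau}$, and our explicit description of this space, do not depend on that choice.
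* We do not prove the Gaudin statement for the twelve non-real exceptional spetsial groups.

Now let $W$ be a finite Coxeter group with open dominant chamber $V_+\subset V_{\mathbb R}$. Extend the invariant scalar product bilinearly to $V$. Give $\mathbb CW$ its standard orthonormal basis $(e_w)$, and identify elements of $\mathbb CW$ with left multiplication operators. For $\xi\in V$ put
$$D_y(x,\xi)=D_y(x)+A_y(\xi),\qquad A_y(\xi)e_w=(y,w\xi)e_w .$$
For $x,\xi\in V_+$ and $t>0$, the operators $D_y(x,t\xi)$ commute and have simple joint spectrum (§4.2). Label by $w$ the eigenline tending to $\mathbb Ce_w$ as $t\to\infty$. Let $p_w\in V^*$ be the limit of its eigenvalue as $t\to0$. Up to left/right and sign conventions, the fibres of $w\mapsto p_w$ are the Calogero–Moser cells of [BR, BG].

**Theorem B.** *For every finite Coxeter group and all $x,\xi\in V_+$, we have $p_w=p_{w'}$ if and only if $w,w'$ lie in the same Kazhdan–Lusztig right cell. The corresponding eigenspace of $\mathcal G_x$ in $\mathbb CW$ affords the character of that cell.*

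Theorem A also extends the main enumeration formula of [CD].

**Corollary C.** *Let $W$ be as in Theorem A, with Coxeter number $h$, and let $\mathcal C$ be the conjugacy class of a Coxeter element. For $x\in V^{\rm reg}$ and $y\in V$, put $\omega(s)=\alpha_s(y)/\alpha_s(x)$ and $\mathsf L=\sum_s\omega(s)(1-s)|_V$. Then*
$$\sum_{k\ge0}\frac{t^k}{k!}\sum_{s_1\cdots s_k\in\mathcal C}\omega(s_1)\cdots\omega(s_k)=\frac{e^{t\sum_s\omega(s)}}{h}\det\bigl(1-e^{-t\mathsf L}\bigr),$$
*where the $s_i$ run over reflections.*

The tower weights of [CD] are limits of these weights, by the next proof.

## 2. Tower algebras as limits

For the standard tower of $G(m,1,n)$, the following degeneration appears in [La1].

**Lemma 1.** *For every $W$, $\mathcal K_{\rm Gau}\subset\mathcal K_{\rm tow}$.*

*Proof.* Given a tower, choose $y_i\in V^{W_{i-1}}\setminus V^{W_i}$ and put $x_\epsilon=\sum_i\epsilon^{n-i}y_i$. If $s\in W_j\setminus W_{j-1}$, then $\alpha_s(y_j)\ne0$ and $\alpha_s(y_i)=0$ for $i>j$. So $x_\epsilon$ is regular for small $\epsilon\neq0$, and $\alpha_s(\epsilon^{n-i}y_i)/\alpha_s(x_\epsilon)\to\delta_{ij}$. Hence
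$$D_{\epsilon^{n-i}y_i}(x_\epsilon)\longrightarrow R_{W_i}-R_{W_{i-1}} .$$
Every element of the tower algebra is therefore a limit of elements of Gaudin algebras. ∎

## 3. The infinite series

Put $\delta=1$ for $G(m,1,n)$ and $\delta=0$ for $G(m,m,n)$, and let $\zeta=e^{2\pi i/m}$. Brackets around a condition denote its indicator.

### 3.1. The Fourier transform on multipartitions

Let $\mathcal F_{m,n}$ have orthonormal basis $|\mu\rangle$, indexed by the $m$-partitions $\mu=(\mu^0,\dots,\mu^{m-1})$ of $n$. The *residue* of the box in row $i$ and column $j$ of $\mu^a$ is $j-i+\delta[a=0]$. Let $\operatorname{ch}|\mu\rangle$ be the formal sum of the residue sequences of the standard tableaux of shape $\mu$. Put
$$\mathcal N_{m,n}=\ker(\operatorname{ch})\subset\mathcal F_{m,n}.$$

We use a Fock space, as Leclerc and Miyachi [LM] did for constructible characters. Fix $\ell\ge n$. Let $E$ have orthonormal basis $\varepsilon_a$ ($0\le a<m$), let $U$ have orthonormal basis $u_b$ ($0\le b\le2\ell$), and set
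$$\Lambda=\textstyle\bigwedge^{m\ell+\delta}(E\otimes U)\otimes(\det E)^{-\ell}.$$
The *symbol* of $\mu$ has as row $a$ the set of $\ell+\delta[a=0]$ beta-numbers of $\mu^a$. Identify $|\mu\rangle$ with the wedge of the $\varepsilon_a\otimes u_b$ with $b$ in row $a$, taken in lexicographic order.

Such vectors, for all multipartitions whose symbols fit, form a basis of a weight space $\Lambda_0$ for the diagonal torus $\mathbb T\subset GL(E)$. Let $\operatorname{pr}$ be the orthogonal projection onto $\Lambda_0$. Define
$$F=m^{-1/2}(\zeta^{aa'})\in GL(E),\qquad \tilde f=m^{\delta/2}\operatorname{pr}\circ F|_{\Lambda_0}.$$

The entry of $\tilde f$ at $(\nu,\mu)$ vanishes unless the two symbols have the same multiset of entries, so $\tilde f$ preserves $\mathcal F_{m,n}$. When they do, it equals
$$\pm\det(\zeta^{aa'})^{-\ell}\prod_b\det(\zeta^{aa'})_{a\in I_b(\nu),\,a'\in I_b(\mu)}.$$
Here $I_b$ is the set of rows containing $b$, and the sign comes from reordering both wedges by entries instead of rows. This is Malle's formula [Ma, §§4, 6C], in the exterior-power form observed by Cuntz [Cu, La2]. Some conventions use the complex conjugate matrix, which does not affect the proofs.

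**Proposition 2.** *On $\mathcal F_{m,n}$ we have $\operatorname{im}(1-\tilde f)=\mathcal N_{m,n}$.*

*Proof.* Define $S\varepsilon_a=\varepsilon_{a+1}$, with indices mod $m$, and $Z\varepsilon_a=\zeta^a\varepsilon_a$. Then $FS=ZF$ and $FZ=S^{-1}F$.

Define an isometry $\iota$ from $\Lambda_0$ into the $\mathbb T$-invariants of $\Lambda\otimes(E^*)^{\otimes\delta}$ as follows. For $\delta=0$ it is the inclusion. For $\delta=1$ put
$$\iota u=m^{-1/2}\sum_aS^a(u\otimes\varepsilon_0^*).$$
We claim that $\tilde f=\iota^*F\iota$. This is clear for $\delta=0$. For $\delta=1$, note that $S^{-b}FS^a\in\mathbb TF\mathbb T$. So the $m^2$ terms of $\langle F\iota u,\iota u'\rangle$ are equal, and their sum is $m^{1/2}\langle Fu,u'\rangle$.

Since $F$ is unitary, $\tilde f^*u=u$ if and only if $F\iota u=\iota u$. In that case the annihilator of $\iota u$ in $\mathfrak{gl}(E)$ contains the diagonal matrices and their conjugates by $F$. In particular it contains $S$, hence the root components of $S$. With the diagonal matrices, these generate $\mathfrak{gl}(E)$. So $\tilde f^*u=u$ if and only if $\iota u$ is $GL(E)$-invariant. This means that $u$ lies in
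$$\mathcal L=\{\theta(\varepsilon_0^{\otimes\delta}):\theta\in\operatorname{Hom}_{GL(E)}(E^{\otimes\delta},\Lambda)\}.$$

By skew Howe duality [Ho], $\mathcal L$ is an irreducible $\mathfrak{gl}(U)$-module. It contains $|\emptyset\rangle$, which is killed by every matrix unit lowering the index $b$. So $\mathcal L$ is generated from $|\emptyset\rangle$ by the matrix units $u_{\ell+r-1}\mapsto u_{\ell+r}$. Such a unit adds a box of residue $r$ in all possible ways, with coefficient $1$.

Hence $\mathcal L\cap\mathcal F_{m,n}$ is spanned by the vectors
$$\sum_\mu\#\{\text{standard tableaux of shape $\mu$ with residue sequence }\mathbf r\}\,|\mu\rangle .$$
Its orthogonal complement is $\mathcal N_{m,n}$. It is also $\ker(1-\tilde f^*)^\perp=\operatorname{im}(1-\tilde f)$. ∎

### 3.2. Class functions

The irreducible $G(m,1,n)$-module $M_\nu$ is a direct sum over colourings $(a_1,\dots,a_n)\in\{0,\dots,m-1\}^n$ in which colour $a$ occurs $|\nu^a|$ times. Each summand is the tensor product, over $a$, of the Specht module of $\nu^a$ on the letters of colour $a$. Permutations act by relabelling. The diagonal generator $t_k$ acts by $\zeta^{a_k}$.

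For $W=G(m,m,n)$, let $j\in\mathbb Z/m$ have order $d$ dividing $n$. For $W=G(m,1,n)$, allow only $j=0$ and $d=1$. Put $m'=m/d$ and $n'=n/d$. Given an $m'$-partition $\mu$ of $n'$, let $\mu^{(d)}$ be $\mu$ repeated $d$ times. Adding $j$ to all colours defines an operator $\sigma_j$ on $M_{\mu^{(d)}}$ commuting with $W$. Define a linear map $\Phi_j$ from $\mathcal F_{m',n'}$ to class functions by
$$\Phi_j|\mu\rangle(w)=\operatorname{tr}(\sigma_jw\mid M_{\mu^{(d)}}).$$

For $G(m,1,n)$, the map $\Phi_0$ is an isomorphism. For $G(m,m,n)$, Clifford theory [St] gives two facts:

* The space of class functions is the direct sum of the images of the $\Phi_j$, and these images are the eigenspaces of conjugation by $t_1$.
* The kernel of $\Phi_j$ is spanned by the differences between a multipartition and its cyclic rotation.

For $\delta=0$, rotation is the action of $S$, and $\tilde fS=\operatorname{pr}ZF=\tilde f$. So in both cases we may define $f$ by
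$$f\circ\Phi_j=\Phi_j\circ\tilde f .\tag{2}$$

For $j=0$ this is Malle's transform. That is the only summand for $G(m,1,n)$, and for $G(m,m,n)$ with $\gcd(m,n)=1$. For $j\ne0$, formula (2) is the completion mentioned in §1. If $m=2$ or $n=2$, it is the identity on that summand, as Lusztig's transform is.

**Proposition 3.** *If $\Phi_j(u)\in\mathcal K_{\rm tow}$, then $u\in\mathcal N_{m',n'}$.*

*Proof.* Let $G_k\subset W$ be $G(m,1,k)$ or $G(m,m,k)$ respectively, and put $R_k=R_{G_k}$. On the module of an $m$-partition of $k$, the element $R_k$ acts by
$$m\cdot(\text{sum of the residues})-\delta k .\tag{3}$$

Let $c_k$ be the sum of all $d$-cycles on the letters $(k-1)d+1,\dots,kd$. Refine the chain of parabolic subgroups $G_{kd}\times\mathfrak S_i$ ($0\le k<n'$, $1\le i\le d$) to a tower. Its algebra contains every $R_{kd}$. It also contains $c_k$, which is the product of the $d-1$ nonzero Jucys–Murphy elements of the $k$-th copy of $\mathfrak S_d$.

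For $w\in G_{n-d}$ and a $d$-cycle $c$ on the last $d$ letters, we claim
$$\Phi_j|\mu\rangle(wc)=d\sum_{\mu'=\mu-\square}\Phi_j|\mu'\rangle(w).$$
Only colourings fixed by $\sigma_jwc$ contribute to the trace. In these, the last $d$ colours form a coset of $\langle j\rangle$, arranged in one of $d$ ways. Fix the coset and the arrangement. By the branching rule, the corresponding subspace is $\bigoplus M_\nu$, where $\nu$ is obtained by removing one box from each component of $\mu^{(d)}$ in the coset. On this subspace $\sigma_jc$ acts as the colour shift. So only the $\nu$ of the form $\mu'^{(d)}$ contribute, which proves the claim.

Iterating gives, for every polynomial $q$,
$$\Phi_j|\mu\rangle\bigl(q(R_d,R_{2d},\dots,R_n)\,c_1\cdots c_{n'}\bigr)=(d!)^{n'}\sum_{\mathsf t}q(r(\mathsf t)).$$
Here $\mathsf t$ runs over standard tableaux of shape $\mu$. By (3), $r(\mathsf t)$ is a fixed injective affine function of the residue sequence of $\mathsf t$. As $q$ is arbitrary, $\operatorname{ch}u=0$. ∎

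**Proposition 4.** *If $u\in\mathcal N_{m',n'}$, then $\Phi_j(u)\in\mathcal K_{\rm Gau}$.*

*Proof.* By density we may assume that all coordinates $x_k$ are nonzero. Let $s_{kl}$ denote a transposition. The algebra $\mathcal G_x$ is generated by
$$D_k=\delta\sum_{r=1}^{m-1}t_k^r+\sum_{l\ne k}\sum_{r=0}^{m-1}\frac{t_k^rt_l^{-r}}{1-\zeta^rx_l/x_k}\,s_{kl}.$$
Regard the colours $a_k$ as operators on $M_\nu$, and put $g=\prod_kx_k^{a_k}$. For $0\le a,a'<m$ we have
$$\sum_r\frac{\zeta^{r(a-a')}}{1-\zeta^rz}=m\,z^{a'-a}\Bigl(\frac1{1-z^m}-[a'<a]\Bigr).$$
Also $g^{-1}s_{kl}g=(x_l/x_k)^{a_k-a_l}s_{kl}$. Therefore
$$\frac{g^{-1}D_kg+\delta}{m}=Y_k+\sum_{l\ne k}\frac{x_k^m}{x_k^m-x_l^m}s_{kl},\qquad Y_k=\delta[a_k=0]-\sum_{l\ne k}[a_l<a_k]s_{kl}.\tag{4}$$

Let all ratios $x_k/x_{k+1}$ tend to $0$. The commuting operators (4) tend to $X_k=Y_k+\sum_{l<k}s_{kl}$, so the $X_k$ commute. For permutations $w$ we have $wY_kw^{-1}=Y_{w(k)}$. Hence $s_{k,k+1}X_ks_{k,k+1}=X_{k+1}-s_{k,k+1}$, and $s_{k,k+1}$ commutes with $X_l$ for $l\ne k,k+1$. This makes $M_\nu$ a module $N_\nu$ over the degenerate affine Hecke algebra $\mathcal H_n$ of $\mathfrak S_n$.

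In the same limit $D_k\to R_k-R_{k-1}$. Comparing traces of polynomials and using (3), we see that the formal character of $N_\nu$ is $\operatorname{ch}|\nu\rangle$.

Now take $\nu=\mu^{(d)}$ and write $a_k=a_k'+m'b_k$ with $0\le a'_k<m'$. Grouping by $(b_k)$ expresses $M_\nu$ as a sum of copies of $N_\mu^{\otimes d}$. They are indexed by the ordered partitions of $\{1,\dots,n\}$ into $d$ blocks of size $n'$.

In this decomposition, $Y_k$ is the corresponding operator on its own tensor factor, minus $\sum_l[b_l<b_k]s_{kl}$. So the operators (4) are matrices with entries in $\mathcal H_{n'}^{\otimes d}$ that do not depend on $\mu$. The operator $g^{-1}\sigma_jg$ permutes the summands, applies a $d$-cycle $\tau$ to the tensor factors, and multiplies by scalars independent of $\mu$.

The trace of $\tau(h_1\otimes\dots\otimes h_d)$ on $N_\mu^{\otimes d}$ is the trace on $N_\mu$ of the product of the $h_i$ in a fixed order. So for each polynomial $q$ there is an $h\in\mathcal H_{n'}$ with
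$$\Phi_j|\mu\rangle\bigl(q(D_1,\dots,D_n)\bigr)=\operatorname{tr}(h\mid N_\mu)\quad\text{for all }\mu .$$

The formal characters of simple $\mathcal H_{n'}$-modules are linearly independent [Kl, Theorem 5.3.1]. Thus $\operatorname{ch}u=0$ implies $\sum u_\mu[N_\mu]=0$ in the complexified Grothendieck group. It follows that $\sum u_\mu\operatorname{tr}(h\mid N_\mu)=0$. ∎

Conjugation by $t_1$ permutes towers, so $\mathcal K_{\rm tow}$ is the sum of its intersections with the images of the $\Phi_j$. Lemma 1 and Propositions 2–4 now give
$$\mathcal K_{\rm tow}=\mathcal K_{\rm Gau}=\bigoplus_j\Phi_j(\mathcal N_{m',n'})=\operatorname{im}(1-f).\tag{5}$$

## 4. Gaudin eigenspaces are sums of cells

In §§4–5, $W$ is any finite Coxeter group. We study the Knizhnik–Zamolodchikov system with a spectral parameter (compare [Op]) at large imaginary coupling. For a related use of limits of Stokes data, see [ANXZ].

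### 4.1. Facts about cells

Let $H_v$ be the Hecke algebra, with $(T_s-v)(T_s+v^{-1})=0$. Use the Kazhdan–Lusztig basis $C_w\in T_w+\sum_{w'<w}v\mathbb Z[v]T_{w'}$. Write $[\Gamma]$ for the character of a right cell $\Gamma$; the cell $\{1\}$ affords the trivial character. The characters occurring in a two-sided cell form its *family*.

Lusztig's properties P1–P15 of the $\mathbf a$-function hold [L2, Ch. 15; EW]. We also use the following known results.

* **(K1)** If $w,w'$ lie in the same two-sided cell, the coefficient of $C_{w'}$ in $v^{\mathbf a(w)}C_wC_u$ is regular at $v=0$. If they lie in the same right cell, its value at $0$ is nonzero for some $u$ [L2, 18.4].
* **(K2)** The cell characters are the constructible characters. These are obtained from the trivial group by truncated parabolic induction and tensoring with the sign character [L1, G2].
* **(K3)** The special character of a family occurs in every cell character of that family. No member of the family occurs in $\mathbb C[V]$ in lower degree than it does [GP, §6.5].
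* **(K4)** If $\Gamma'$ is a right cell of a standard parabolic subgroup $W_I$, then $\operatorname{Ind}[\Gamma']=\sum[\Gamma]$. The sum is over the right cells partitioning $\Gamma'\cdot{}^IW$, where ${}^IW$ is the set of minimal coset representatives [G1].
* **(K5)** $R$ acts on each constituent of $[\Gamma]$ by $\mathbf a(w_0\Gamma)-\mathbf a(\Gamma)$. This is the real case of [Mi, Proposition 2].

Identify $H_v$ with $\mathbb CW$ as a vector space by $T_w\mapsto e_w$, and let $L(h)$ be left multiplication by $h\in H_v$. For $X\subset W$, let $1_X$ be the coordinate projector.

For $v>0$, left and right multiplication by $T_s$ are symmetric. So the orthogonal projector onto a right ideal has the form $L(h)$, with $h$ central if the ideal is two-sided.

Let $\Gamma$ be a right or two-sided cell. Take the projectors onto the ideals spanned by the $C_w$ with $w\le\Gamma$ and with $w<\Gamma$, in the corresponding cell preorder. Their difference is $L(h_\Gamma)$ for an idempotent $h_\Gamma$, and $h_\Gamma H_v$ is the cell module. By the Gram matrix formula, $h_\Gamma$ is rational in $v$, regular for $v\geq0$, and
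$$L(h_\Gamma)=1_\Gamma+O(v).\tag{6}$$

### 4.2. A cyclic module

For a root $\alpha$ we have
$$[A_y(\xi),s_\alpha]e_w=-(\alpha,y)(\alpha^\vee,w\xi)e_{s_\alpha w}.\tag{7}$$
So $[A_y(\xi),D_{y'}(x)]$ is symmetric in $y,y'$, and the $D_y(x,\xi)$ commute. Put $r_ge_w=e_{wg^{-1}}$. Then $r_gD_y(x,\xi)r_g^{-1}=D_y(x,g\xi)$.

Fix $x\in V_+$. Let $\mathcal M$ be the space of $r$-equivariant polynomial maps $V\to\mathbb CW$. These are the maps $\xi\mapsto\sum_wq(w\xi)e_w$ with $q\in\mathbb C[V]$. The operator $D_y(x,\cdot)$ sends $q$ to $(y,\cdot)q$ plus terms of degree at most $\deg q$. By induction on degree, **$\mathcal M$ is a cyclic module** over these operators, generated by $q=1$.

For $\xi\in V_+$, evaluation $\mathcal M\to\mathbb CW$ is onto. So the real symmetric operators $D_y(x,\xi)$, $y\in V_{\mathbb R}$, have a cyclic vector, and their joint spectrum is simple.

The eigenvalue labelled $w$ is continuous on $V_+$. Near $\xi=0$ it is close to one of the finitely many eigenvalues at $0$. Thus $p_w$ is independent of $\xi\in V_+$. We may therefore take $\xi$ *generic*, meaning that $A=A_x(\xi)$ has distinct diagonal entries.

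By Rellich's theorem there is an orthogonal matrix $O(t)$, analytic on $[0,\infty]$ with $O(\infty)=1$, such that
$$\theta(t)=O(t)^{-1}(A+R/t)O(t)$$
is diagonal. The entries of $\theta(t)$ are distinct except at finitely many $t$. So the columns of $O(t)$ span the labelled joint eigenlines. Since $R$ has zero diagonal, $\theta(t)-A$ vanishes to order two at $\infty$.

For $X\subset W$ put $\epsilon_X=O(0)1_XO(0)^{-1}$. The $\epsilon_X$, with $X$ a fibre of $w\mapsto p_w$, are the primitive idempotents of $\mathcal G_x$, and they span it.

### 4.3. Monodromy

Let $\lambda>0$ and $v=e^{-\pi\lambda}$. For $\eta\in V$, consider the flat, $W$-equivariant system
$$\partial_y\psi=i\lambda D_y(z,\eta)\psi\qquad(z\in V^{\rm reg}).\tag{8}$$
A solution on $V_+$ extends uniquely to the contractible set $\Omega=(V_{\mathbb R}+i\overline{V_+})\cap V^{\rm reg}$. Define
$$(T_w\psi)(z)=w\,\psi(w^{-1}z)\qquad(z\in V_+).$$

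This is the usual monodromy action of $H_v$; we recall why. If $s$ is simple with root $\alpha$ and $sw>w$, then $w^{-1}\alpha$ is positive. So the paths defining $T_sT_w$ and $T_{sw}$ pass the last wall on the same side, and $T_sT_w=T_{sw}$. On a line perpendicular to the wall of $s$, the system has a fundamental matrix $G(\tau)\tau^{i\lambda s}$, with $G$ holomorphic and $sG(-\tau)s=G(\tau)$. Thus $T_s$ is conjugate to $se^{-\pi\lambda s}$, which satisfies the quadratic relation.

Evaluating solutions at $x$ gives a representation $\rho_\eta$ of $H_v$ on $\mathbb CW$, entire in $\eta$. The operators $\rho_0(h)$ commute with all $r_g$, so they lie in $\mathbb CW$. The operators $\rho_0(T_w)$ are continuous in $\lambda\ge0$ and equal $w$ at $\lambda=0$.

**Lemma 5.** *The equation $\Psi'=i\lambda(A+R/t)\Psi$ has a unique solution with $e^{-i\lambda tA}\Psi(t)\to1$ as $t\to+\infty$. This solution is unitary, and*
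$$\rho_{t\xi}(h)=\Psi(t)L(h)\Psi(t)^{-1}\qquad(t>0,\ h\in H_v).\tag{9}$$

*Proof.* Take $\eta=\xi$ in (8), write $A_y=A_y(\xi)$, and define
$$B(z)e_w=\sum_{\alpha>0}\frac{e_{s_\alpha w}}{(\alpha,z)(\alpha^\vee,w\xi)}.$$
By (7), $[A_y,B(z)]=-D_y(z)$. The substitution $\psi=(1+B)u$ turns (8) into $\partial_yu=(i\lambda A_y+N_y(z))u$. Far out in any cone over a compact subset of $V^{\rm reg}$, we have $\|N_y(z)\|\le C|y||z|^{-2}$. On the ray $z=tx$ this perturbation is integrable, which gives $\Psi$. It is unitary because its equation is skew-Hermitian.

For $z\in\Omega$ put $u=e^{i\lambda(z,\xi)}b$ and $\tilde A_z=A_z-(z,\xi)$. Consider
$$b(z)=e_1-\int_1^\infty e^{-i\lambda(t-1)\tilde A_z}N_z(tz)\,b(tz)\,dt .\tag{10}$$
The exponential has norm at most $1$, since $\operatorname{Im}(z,w\xi-\xi)\le0$. So (10) is a contraction far out in any cone over a compact subset of $\Omega$.

Extending along rays, we get a solution $\psi$ of the radial part of (8). It is continuous on $\Omega$ and holomorphic in the interior, and $b(tz)=e_1+O(t^{-1})$ locally uniformly.

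We check that $\psi$ solves all of (8). For $z$ in the interior, Cauchy's estimate gives $(\partial_yb)(tz)=O(t^{-2})$. The components $b_w(tz)$ with $w\neq1$ are also $O(t^{-2})$, since their kernels in (10) decay exponentially. Hence $\chi=\partial_y\psi-i\lambda D_y(z,\xi)\psi$ satisfies
$$t\chi(tz)=e^{i\lambda t(z,\xi)}O(t^{-1}).$$
By flatness, $t\chi(tz)$ solves the radial equation. Its amplitude therefore solves (10) without the term $e_1$, and so vanishes. Thus $\psi$ solves (8) in the interior, and on $\Omega$ by continuity.

Finally,
$$(T_w\psi)(tx)=w\psi(tw^{-1}x)=e^{i\lambda t(x,w\xi)}(e_w+o(1)).$$
So $(T_w\psi)(tx)=\Psi(t)e_w$, and $H_v$ acts by $L$ in this basis of solutions. Rescaling $z$ by $t$ replaces $\xi$ by $t\xi$, which gives (9). ∎

### 4.4. The adiabatic limit

The next lemma is a form of the adiabatic theorem [Ka].

**Lemma 6.** *For $X\subset W$, the difference $\Psi(t)1_X\Psi(t)^{-1}-O(t)1_XO(t)^{-1}$ tends to $0$ as $\lambda\to+\infty$, uniformly for $t>0$.*

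*Proof.* Write $\Psi=O\Theta b$, where $\Theta$ is diagonal unitary, $\Theta'=i\lambda\theta\Theta$ and $e^{-i\lambda tA}\Theta\to1$. Then $b$ is unitary, $b(\infty)=1$, and $b'=-\Theta^{-1}K\Theta b$ with $K=O^{-1}O'$. The matrix $K$ is integrable on $(0,\infty)$ and has zero diagonal.

Put $I(t)=\int_t^\infty\Theta^{-1}K\Theta$. Then $\sup\|I\|\to0$ as $\lambda\to\infty$. Indeed, small neighbourhoods of $0$, of $\infty$ and of the finitely many crossings contribute arbitrarily little, and on the remaining compact intervals we can integrate by parts.

Since $b(t)=1+I(t)b(t)+\int_t^\infty Ib'$, we get $\|b-1\|\le(1+\|K\|_{L^1})\sup\|I\|$. As $\Theta$ commutes with $1_X$, the lemma follows. ∎

**Proposition 7.** *Each fibre $X$ of $w\mapsto p_w$ is a union of right cells, and $\epsilon_X\mathbb CW$ affords $\sum_{\Gamma\subset X}[\Gamma]$.*

*Proof.* Let $S_\lambda$ be a limit point of the unitary matrices $\Psi(t)$ as $t\to0$. By (9), $\rho_0(h)=S_\lambda L(h)S_\lambda^{-1}$. So $\rho_0:H_v\to\mathbb CW$ is injective, hence an isomorphism. By Lemma 6,
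$$S_\lambda1_YS_\lambda^{-1}\to\epsilon_Y\qquad(\lambda\to\infty,\ Y\subset W).\tag{11}$$

For a right cell $\Gamma$, the idempotent $\rho_0(h_\Gamma)$ varies continuously with $\lambda\ge0$. At $\lambda=0$ its right ideal affords $[\Gamma]$. By (6) and (11) it tends to $\epsilon_\Gamma$. Therefore $\epsilon_\Gamma\in\mathbb CW$, and $\epsilon_\Gamma\mathbb CW$ affords $[\Gamma]$.

Let $\mathbf c$ be a two-sided cell and $u\in W$. The vectors $h_{\mathbf c}C_w$ ($w\in\mathbf c$) and $(1-h_{\mathbf c})T_w$ ($w\notin\mathbf c$) tend to the standard basis as $v\to0$. So right multiplication by $v^{\mathbf a(\mathbf c)}C_uh_{\mathbf c}$ converges, and the entries of its limit on $\mathbf c\times\mathbf c$ are the values in (K1).

This right multiplication commutes with $L(\rho_0^{-1}\epsilon_X)$, which tends to $1_X$ by (11). So its limit commutes with $1_X$. By (K1), $X$ cannot separate two elements of a right cell. ∎

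## 5. Proof of Theorem B

It remains to show that each fibre contains only one right cell. Fix a two-sided cell $\mathbf c$, and let $\epsilon\in\mathbb CW$ be the central idempotent of its family. Since central idempotents form a finite set, $\rho_0(h_{\mathbf c})=\epsilon$ for all $\lambda\ge0$. We shall deform $\epsilon$ holomorphically in $\xi$. Below, $C$ and $c$ denote positive constants.

### 5.1. Complex values of $\lambda$

Fix a generic $\xi\in V_+$. We use superadiabatic projectors, following Nenciu [Ne].

**Lemma 8.** *On a neighbourhood of $[1,\infty]$ in the Riemann sphere there are holomorphic matrices $P_j(t)$ with $\|P_j\|\le C^{j+1}j!$, such that $P_0=O1_{\mathbf c}O^{-1}$ and*
$$P_{j-1}'=i[A+R/t,P_j],\qquad P_j(\infty)=0\qquad(j\ge1).$$

*Proof.* We first work near a small closed ball. Let $\partial$ be a holomorphic vector field, $G$ a holomorphic matrix with distinct eigenvalues, and $P_0$ a spectral projector of $G$.

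A formal gauge transformation in powers of $\lambda^{-1}$ diagonalises $\partial-i\lambda G$ order by order, because $\operatorname{ad}G$ is invertible on matrices that are off-diagonal in an eigenbasis. Conjugating a constant diagonal idempotent by it gives a formal idempotent $P=\sum\lambda^{-j}P_j$ with $\partial P=i\lambda[G,P]$. Its coefficients satisfy
$$i[G,P_j]=\partial P_{j-1},\qquad P_j-P_0P_j-P_jP_0=\sum_{0<k<j}P_kP_{j-k}.\tag{12}$$
Relative to $P_0$, the first equation determines the off-diagonal blocks of $P_j$, and the second determines the diagonal blocks. So $P$ is unique.

Let $d$ be the distance to the boundary of the ball, and put $n_j=\sup(d^j\|P_j\|)/j!$. Cauchy's estimate with radius $d/(j+1)$, together with (12), gives
$$n_j\le C\Bigl(n_{j-1}+\sum_{0<k<j}n_kn_{j-k}\Bigr).$$
The corresponding majorant series solves a quadratic equation, so $n_j$ grows at most exponentially.

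Apply this near each point $tx\in V^{\rm reg}$, $1\le t<\infty$, with $\partial=\partial_y$ and $G=D_y(z,\xi)$. Simplicity of the joint spectrum lets us choose $y$ so that $G$ has distinct eigenvalues.

The resulting $P$ is flat in every direction $y'$. Indeed, $Y=\partial_{y'}P-i\lambda[D_{y'}(z,\xi),P]$ is flat in direction $y$ and satisfies $Y=PY+YP$. Its leading coefficient $Y_0$ commutes with $G$, hence with $P_0$. So $(1-2P_0)Y_0=0$, and $Y=0$.

Restrict these series to the line $\mathbb Cx$. Near $t=\infty$, apply the local construction with $\partial=d/dt$ and $G=A+R/t$. By uniqueness the series glue, and compactness gives a uniform bound. As $d/dt$ vanishes at $\infty$, (12) gives $P_j(\infty)=0$ for $j\geq1$. ∎

**Lemma 9.** *For some $\phi_0>0$, the function $\lambda\mapsto\rho_\xi(h_{\mathbf c})$ extends holomorphically and boundedly to the region where $|\arg\lambda|\le\phi_0$ and $|\lambda|$ is large.*

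*Proof.* In the variable $s=\lambda t$, the radial equation is $d\Psi/ds=i(A+\lambda R/s)\Psi$. The gauge $1+\lambda B(x)/s$ makes the perturbation integrable. So the solution normalised at $s=+\infty$ is entire in $\lambda$, and it continues to $\operatorname{Re}s>0$. This continues $\Psi$, and by (9) it continues $\rho_\xi(h_{\mathbf c})$.

Let $\phi=\arg\lambda$ be small. Let $\gamma$ be the path in the $t$-plane from $1$ along the unit circle to $e^{-i\phi}$, and then along the ray to $\infty$. On the ray, $\lambda\,dt$ is real and $\|\operatorname{Im}\theta(t)\|\le C|\phi||t|^{-2}$. Thus $\int_\gamma\|\operatorname{Im}(\lambda\theta\,dt)\|\le C|\phi\lambda|$. Gronwall's inequality for $(O^{-1}\Psi)'=(i\lambda\theta-K)O^{-1}\Psi$ gives
$$\|\Psi^{\pm1}\|\le Ce^{C|\phi\lambda|}\quad\text{on }\gamma .$$

Put $P^{(N)}=\sum_{j\le N}\lambda^{-j}P_j$, where $N$ is the integer part of a small fixed multiple of $|\lambda|$. By Lemma 8, $P^{(N)}$ is bounded and $\int_\gamma\|\lambda^{-N}P_N'\|\,|dt|\le Ce^{-c|\lambda|}$. Moreover
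$$(\Psi^{-1}P^{(N)}\Psi)'=\lambda^{-N}\Psi^{-1}P_N'\Psi,$$
and $\Psi^{-1}P^{(N)}\Psi\to1_{\mathbf c}$ at the end of $\gamma$. Integrate along $\gamma$ and use (6) with $v=e^{-\pi\lambda}$. After adjusting constants we obtain
$$\|\Psi(1)L(h_{\mathbf c})\Psi(1)^{-1}-P^{(N)}(1)\|\le Ce^{(C|\phi|-c)|\lambda|},$$
with $C,c$ independent of $\phi$. This is bounded for small $|\phi|$. ∎

### 5.2. A holomorphic idempotent

**Lemma 10.** *Near $0\in V$ there is a holomorphic idempotent $E(\xi)$ commuting with all $D_y(x,\xi)$, with $E(0)=\epsilon$ and $E(g\xi)=r_gE(\xi)r_g^{-1}$.*

*Proof.* For $\xi\in V$ define $\Pi(\lambda,\xi)=\sum_k\Pi_k$ by
$$\Pi_0=\epsilon,\qquad(k-i\lambda\operatorname{ad}R)\Pi_k=i\lambda[A_x(\xi),\Pi_{k-1}].$$
Each $\Pi_k$ is rational in $\lambda$, and is an equivariant homogeneous polynomial of degree $k$ in $\xi$. For $\lambda>0$ and generic $\xi\in V_+$, formula (9) shows that the Taylor coefficients of $t\mapsto\rho_{t\xi}(h_{\mathbf c})$ obey this recursion. In that case, therefore, $\Pi(\lambda,\xi)=\rho_\xi(h_{\mathbf c})$.

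*Growth.* The operator $\operatorname{ad}R$ is self-adjoint, and its spectrum is a finite set $\mathcal E$ of integers. All poles lie in
$$\Sigma=\{\lambda: i\lambda l\in\mathbb Z_{>0}\text{ for some }l\in\mathcal E\}.$$
This is a subset of a lattice in $i\mathbb R$, and $0\notin\Sigma$.

Fix a small $\beta>0$ and suppose $\operatorname{dist}(\lambda,\Sigma)\ge\beta$. The numbers $d_k=\min_{l\in\mathcal E}|k-i\lambda l|$ are at least $\beta$. For each $r$, at most $|\mathcal E|(2r+1)$ of them are $\le r$. Hence $d_1\cdots d_k\ge c^kk!$, and
$$\|\Pi_k\|\le C\,\frac{(C|\lambda||\xi|)^k}{k!}.\tag{13}$$
So $\Pi$ is holomorphic off $\Sigma$, with at most exponential growth at distance $\geq\beta$ from $\Sigma$.

*Removing the poles.* The term $\Pi_k$ is regular at $\sigma\in\Sigma$ if $k<|\sigma|$. By (13) there is an $r_0>0$ such that
$$\sum_{k\ge|\sigma|}\|\Pi_k\|\le Ce^{-|\sigma|}\qquad(|\lambda-\sigma|=\beta,\ |\xi|<r_0).$$
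By Cauchy's formula, the principal part of $\Pi$ at $\sigma$ has norm at most $Ce^{-|\sigma|}/|\lambda-\sigma|$ for $|\lambda-\sigma|\ge2\beta$.

The sum $Q(\lambda,\xi)$ of the principal parts therefore converges. It is holomorphic and equivariant in $\xi$, and it tends to $0$ along every non-vertical ray in the $\lambda$-plane. The difference $\Pi-Q$ is entire in $\lambda$, and of exponential type by the maximum principle.

*Constancy.* Let $\xi\in V_+$ be generic with $|\xi|<r_0$. By Lemma 9, $\Pi-Q$ is bounded on the rays $\arg\lambda=\pm\phi_0$. Since $\Pi(-\bar\lambda,\xi)=\overline{\Pi(\lambda,\xi)}$, it is also bounded on the opposite rays. These four rays cut the plane into sectors of angle less than $\pi$. By the Phragmén–Lindelöf and Liouville theorems, $\Pi-Q$ is constant in $\lambda$.

Compare $\lambda=0$ with $\lambda\to+\infty$, using (6), (9) and Lemma 6. This gives
$$\epsilon-Q(0,\xi)=O(1)1_{\mathbf c}O(1)^{-1}.$$
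Put $E(\xi)=\epsilon-Q(0,\xi)$. On a nonempty open subset of $V_{\mathbb R}$, it is an idempotent commuting with the $D_y(x,\xi)$. By the identity theorem, this holds for all $|\xi|<r_0$. Finally, $Q(0,0)=0$. ∎

### 5.3. End of the proof

The last step adapts an argument of Bonnafé and Rouquier on minimal $b$-invariants [BR].

Let $X$ be a fibre of $w\mapsto p_w$, with eigenvalue $p$. Let $\mathcal M_k\subset\mathcal M$ be the submodule of maps vanishing to order at least $k$ at $0$. On $\mathcal M_j/\mathcal M_{j+1}$, the operator $D_y(x,\cdot)$ acts as $D_y(x)$, so the action is semisimple. Its $p$-eigenspace is
$$\mathcal Q_j=(\mathbb C[V]_j\otimes\epsilon_X\mathbb CW)^W .$$

The generalised $p$-eigenspace of $\mathcal M/\mathcal M_k$ is cyclic over a local ring, so it is indecomposable. The idempotent $E$ of Lemma 10 therefore acts on it by $0$ or by $1$. On each subquotient $\mathcal Q_j$ with $j<k$, $E$ acts as $\epsilon$.

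Every irreducible representation of $W$ occurs in $\mathbb C[V]$. Taking $k$ large thus gives $\epsilon\epsilon_X\in\{0,\epsilon_X\}$. This holds for every two-sided cell. By Proposition 7, $X$ lies in a single two-sided cell.

Let $j$ be minimal with $\mathcal Q_j\ne0$. Then $\mathcal Q_j$ is a quotient of the cyclic module $\mathcal M$ on which the operators act by scalars. Hence
$$1=\dim\mathcal Q_j=\sum_{\Gamma\subset X}\langle[\Gamma],\mathbb C[V]_j\rangle .$$
By (K3), every summand is positive. So $X$ is a single right cell, and Proposition 7 gives its character. This proves Theorem B. ∎

## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* The groups $G(m,1,n)$ and $G(m,m,n)$ are covered by (5). Let $W$ be any finite Coxeter group, and let $\mathcal K_{\rm cell}$ be the orthogonal complement of its cell characters.

By Theorem B, for $x\in V_+$ the idempotents $\epsilon_\Gamma$ form a basis of $\mathcal G_x$, and $\varphi(\epsilon_\Gamma)=\langle\varphi,[\Gamma]\rangle$ for every class function $\varphi$. So $\varphi$ vanishes on $\mathcal G_x$ if and only if $\varphi\in\mathcal K_{\rm cell}$. Every real regular point is conjugate to a point of $V_+$, and $V_+$ is Zariski dense in $V$. With Lemma 1, this gives
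$$\mathcal K_{\rm cell}=\mathcal K_{\rm Gau}\subset\mathcal K_{\rm tow}.$$

We prove $\mathcal K_{\rm tow}\subset\mathcal K_{\rm cell}$ by induction on the rank; rank $0$ is trivial. Membership in $\mathcal K_{\rm tow}$ is preserved by three operations:

* restriction to a parabolic subgroup, because its towers extend to towers of $W$;
* tensoring with the sign character, which sends each $R_{W_i}$ to its negative;
* projection onto an eigenspace of $R$, because $R$ lies in every tower algebra.

By (K2), it suffices to show that the truncated induction $\gamma$ of a cell character $[\Gamma']$ of a proper $W_I$ is an $R$-eigencomponent of $\operatorname{Ind}[\Gamma']$. Indeed, if $\varphi'$ is the corresponding eigencomponent of $\varphi\in\mathcal K_{\rm tow}$, then
$$\langle\varphi,\gamma\rangle=\langle\operatorname{Res}\varphi',[\Gamma']\rangle=0$$
by induction.

Let $\Gamma_0$ be the right cell of $W$ containing $\Gamma'$. Every other cell $\Gamma$ in (K4) satisfies $\Gamma<_R\Gamma_0$. By P4, P10 and P12,
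$$\mathbf a(\Gamma)>\mathbf a(\Gamma_0)=\mathbf a(\Gamma'),$$
so $\gamma=[\Gamma_0]$. Multiplication by $w_0$ reverses the cell order, so $\mathbf a(w_0\Gamma)\le\mathbf a(w_0\Gamma_0)$. By (K5), $[\Gamma_0]$ is exactly the component with the largest eigenvalue of $R$. Thus $\mathcal K_{\rm tow}=\mathcal K_{\rm Gau}=\mathcal K_{\rm cell}$.

It remains to identify this space with $\operatorname{im}(1-f)$. In type $A$ both are zero, since $f=1$ and every irreducible character is a cell character. Types $B$, $D$ and $I_2(m)$ are covered by (5). For the six remaining groups, $\operatorname{im}(1-f)=\mathcal K_{\rm tow}$ was verified in [Mi]. ∎

*Proof of Corollary C.* The centraliser of a Coxeter element $c$ has order $h$. So the left side is the value of $h^{-1}\sum_\chi\chi(c^{-1})\chi$ at $e^{tD_y(x)}\in\mathcal G_x$. By (1) and Theorem A, we may replace this class function by $h^{-1}\sum_k(-1)^k\Lambda^kV$.

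Since $1-s$ has rank one on $V$, it acts on the exterior algebra as a derivation. Hence $e^{tD_y(x)}$ acts on $\Lambda^kV$ as $e^{t\sum_s\omega(s)}\Lambda^k(e^{-t\mathsf L})$. The alternating sum of the traces gives the formula. ∎

## References

[ANXZ] A. Alekseev, A. Neitzke, X. Xu, Y. Zhou, *WKB asymptotics of Stokes matrices, spectral curves and rhombus inequalities*, Comm. Math. Phys. 405 (2024).

[BG] C. Bonnafé, J. Germoni, *Calogero–Moser cells of dihedral groups at equal parameters*, arXiv:2112.13683.

[BGW] A. Brochier, I. Gordon, N. White, *Gaudin algebras, RSK and Calogero–Moser cells in type A*, arXiv:2012.10177.

[BMR] M. Broué, G. Malle, R. Rouquier, *Complex reflection groups, braid groups, Hecke algebras*, J. Reine Angew. Math. 500 (1998).

[BR] C. Bonnafé, R. Rouquier, *Cherednik algebras and Calogero–Moser cells*, arXiv:1708.09764.

[CD] G. Chapuy, T. Douvropoulos, *Coxeter factorizations with generalized Jucys–Murphy weights and matrix tree theorems for reflection groups*, Proc. Lond. Math. Soc. 126 (2023).

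[Cu] M. Cuntz, *Fusion algebras for imprimitive complex reflection groups*, arXiv:math/0610842.

[EW] B. Elias, G. Williamson, *The Hodge theory of Soergel bimodules*, Ann. of Math. 180 (2014).

[G1] M. Geck, *On the induction of Kazhdan–Lusztig cells*, Bull. Lond. Math. Soc. 35 (2003).

[G2] M. Geck, *Left cells and constructible representations*, Represent. Theory 9 (2005).

[GP] M. Geck, G. Pfeiffer, *Characters of finite Coxeter groups and Iwahori–Hecke algebras*, Oxford, 2000.

[Ho] R. Howe, *Perspectives on invariant theory*, The Schur Lectures, Israel Math. Conf. Proc. 8 (1995).

[JL] N. Jacon, A. Lacabanne, *On Calogero–Moser cellular characters for imprimitive complex reflection groups*, arXiv:2204.01014.

[Ka] T. Kato, *On the adiabatic theorem of quantum mechanics*, J. Phys. Soc. Japan 5 (1950).

[Kl] A. Kleshchev, *Linear and projective representations of symmetric groups*, Cambridge, 2005.

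[L1] G. Lusztig, *Sur les cellules gauches des groupes de Weyl*, C. R. Acad. Sci. Paris 302 (1986).

[L2] G. Lusztig, *Hecke algebras with unequal parameters*, CRM Monograph Series 18, 2003.

[La1] A. Lacabanne, *On a conjecture about cellular characters for the complex reflection group $G(d,1,n)$*, Ann. Math. Blaise Pascal 27 (2020).

[La2] A. Lacabanne, *Fourier matrices for $G(d,1,n)$ from quantum general linear groups*, arXiv:2011.11332.

[LM] B. Leclerc, H. Miyachi, *Constructible characters and canonical bases*, J. Algebra 277 (2004).

[LTV] A. Lacabanne, D. Tubbenhauer, P. Vaz, *On Hecke and asymptotic categories for a family of complex reflection groups*, arXiv:2409.01005.

[Ma] G. Malle, *Unipotente Grade imprimitiver komplexer Spiegelungsgruppen*, J. Algebra 177 (1995).

[Mi] J. Michel, *Tower equivalence and Lusztig's truncated Fourier transform*, arXiv, July 2022.

[Ne] G. Nenciu, *Linear adiabatic theory. Exponential estimates*, Comm. Math. Phys. 152 (1993).

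[Op] E. Opdam, *Dunkl operators, Bessel functions and the discriminant of a finite Coxeter group*, Compositio Math. 85 (1993).

[St] J. Stembridge, *On the eigenvalues of representations of reflection groups and wreath products*, Pacific J. Math. 140 (1989).
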